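# Rapidly decreasing solutions of the Navier–Stokes equations in $\mathbb R^3$ and in the half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonzero solutions of the unforced three-dimensional Navier–Stokes equations whose velocity and pressure are Schwartz functions of space and time. We do this in $\mathbb R^3$ and in the half-space with the no-slip condition. In $\mathbb R^3$ this solves a problem raised by Dobrokhotov and Shafarevich in 1996; the fastest spatial decay previously known was $|x|^{-8}$. In the half-space no symmetry is needed.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$ or $\mathbb R^3_+=\{x=(x',y):y>0\}$, and write $u=(u',u_3)$. We consider
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0.\tag{NS}$$
The pressure normally destroys spatial localization at once. The question is whether a nonzero flow can escape this effect.

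**Known results in $\mathbb R^3$.** Generic localized data develop a tail $|x|^{-4}$ [5, 4]. A rapidly decreasing flow must satisfy $\int\nabla^2h:u\otimes u\,dx=0$ at every time, for every harmonic polynomial $h$. Whether a nonzero such flow exists was asked in [6]; see [2, §1].

Brandolese [2] classified what discrete symmetry can achieve. The best rate is $|x|^{-8}$, for icosahedral flows. Gallay and Wayne [9] obtained arbitrary algebraic decay in time, but not in space. Brandolese and Pageard [3] obtained any fixed algebraic rate by adding an external force. They record that, as of May 2026, no unforced flow decaying faster than $|x|^{-8}$ was known.

**Known results in $\mathbb R^3_+$.** Here even integrability is usually lost. Li, Wang and Xie [12] identified the leading tail, of order $|x|^{-3}$. They showed that $u(t)\in L^1$ exactly when two coefficients $\mathscr A_1(t),\mathscr A_2(t)$ vanish, and gave conditions on the data under which these do not vanish. Integrable flows were known under symmetry assumptions; see Han [10] and the discussion in [12].

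Call a field *mirror symmetric* if $u'$ is even and $u_3$ is odd in $y$.

**Theorem.** *Let $\Omega=\mathbb R^3$ or $\mathbb R^3_+$. Let $a\in C_c^\infty(\mathbb R^3_+)$ be any real divergence-free field, extended by mirror symmetry if $\Omega=\mathbb R^3$. For all small $\varepsilon>0$ there is a real smooth solution $(u^\varepsilon,p^\varepsilon)$ of (NS) on $\overline\Omega\times[0,\infty)$ such that*
$$\sup_{x,t}\,(1+|x|+t)^N\big(|\partial_{x,t}^\gamma u^\varepsilon|+|\partial^\gamma_{x,t}p^\varepsilon|\big)<\infty\quad\text{for all }N,\gamma,$$
*and $\|u^\varepsilon(\cdot,0)-\varepsilon a\|_{L^\infty}=o(\varepsilon)$ as $\varepsilon\to0$.*

For $a\ne0$ and small $\varepsilon$ these solutions are nonzero. If $\operatorname{curl}(a\cdot\nabla a)\neq0$, their nonlinear term is not a gradient, unlike that of radial planar flows. In the half-space the entire algebraic tail vanishes for all time, not only the term found in [12]. The solutions are small and not explicit, and we do not claim exponential decay.

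**Method.** The tail is governed by countably many moments, each a function of $t$. We cancel them by adding wide, thin heat flows. The contributions of these flows are Laplace transforms in $t$. To invert them, we need the moments to be holomorphic in a sector *wider than a half-plane*. We obtain this by complex scaling in $x$.

Each correction loses some angle. The losses can be made summable because the scaled equations remain solvable as the vertical viscosity becomes purely imaginary (Lemma 1).

We borrow complex scaling from Aguilar and Combes [1], the extension operator from Seeley [14], and local smoothing norms from Kenig, Ponce and Vega [11]. The quadratic corrections follow the idea of Nash [13] and of the Mikado flows of Daneri and Székelyhidi [7]. Half-space formulas of the kind used below are classical [15, 8].

## 2. The complex-scaled equations

### 2.1. Slices

Put $D_zx=(e^{2z}x',e^zy)$ and $\sigma_*=1/100$. For $\sigma_*\le\sigma\le2\sigma_*$ and small $\eta\ge0$, let
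$$\Pi(\sigma,\eta)=\{(\theta,\omega):|\theta|<\sigma,\ |\omega-2\theta|<\tfrac\pi2-\eta,\ |\omega-4\theta|<\tfrac\pi2-\sigma_*-\eta\}.$$
This convex set projects onto the interval $|\omega|<\frac\pi2+2\sigma-\eta$.

A *family* is a function $f_{z,z'}(x,t)$ that is holomorphic in $(z,z')$ for $(\operatorname{Im}z,\operatorname{Im}z')\in\Pi(\sigma,0)$ and equals $f_{0,0}(D_zx,e^{z'}t)$ for real $z,z'$. Its *slice* $(\theta,\omega)$ is $f_{i\theta,i\omega}$. The physical function is the real slice $f_{0,0}$.

On a slice we use the following conventions.

- $\nabla$ means $(e^{-2i\theta}\nabla_{x'},e^{-i\theta}\partial_y)$. The operators div, curl, $\Delta$ and the whole-space Leray projector $\mathbb P$ are formed with this $\nabla$.
- Explicit holomorphic functions are evaluated at $(D_{i\theta}x,e^{i\omega}t)$. Moments use the corresponding complex volume element.
- Norms, space-time derivatives $\partial^\gamma$ and Fourier transforms refer to the real variables $(x',y,t)$. The dual variables are $(\xi,k,\tau)$, and $\zeta=(\xi,k)$.

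The heat operator becomes $\partial_t-L$, where
$$L=\alpha_1\Delta_{x'}+\alpha_2\partial_y^2,\qquad\alpha_1=e^{i(\omega-4\theta)},\quad\alpha_2=e^{i(\omega-2\theta)}.$$
On $\Pi(\sigma,\eta)$ we have $\operatorname{Re}\alpha_1\ge c$ and $\operatorname{Re}\alpha_2> c\eta$, with $c>0$ absolute.

### 2.2. Extensions, cutoffs and profiles

Fix a real function $\psi$ such that, with absolute convergence,
$$\int_0^\infty r^j\psi(r)\,dr=(-1)^j\qquad(j\in\mathbb Z).$$
One is obtained by Mellin inversion from $e^{s^2}\sum_j(-1)^je^{-j^2}\frac{\sin\pi(s-j)}{\pi(s-j)}$.

Extend functions of $t\ge0$ to $\mathbb R$ by
$$Ef(-t)=\int_0^\infty\psi(r)f(t/r)\,dr\qquad(t>0).$$
This operator is bounded on $L^p$ and $H^1$ and commutes with dilations. Also $\partial_t^jE=E_j\partial_t^j$, where $E_j$ is an operator of the same kind, with $\psi$ replaced by $(-r)^{-j}\psi$. If $f$ is Schwartz, then $Ef$ is Schwartz and *all its moments vanish*. Let $E^y$ be the same extension in $y$.

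The function $\chi(s)=\int\psi(r)e^{-(1+r)s}dr$ is smooth on $\operatorname{Re}s\ge0$ and holomorphic inside. It and its derivatives are $O(e^{-\operatorname{Re}s})$, and $1-\chi$ is flat (vanishes to infinite order) at $0$. For $\rho\ge1$ define the family
$$\chi_\rho=\chi(x\cdot x/\rho^2)\,\chi\big(\sqrt{t/\rho^\beta}\big).$$
The small absolute constant $\beta$ is fixed in §3. We also use an ordinary smooth cutoff $\varphi$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

Let $\mathscr F(\mathbb R^n)$ consist of the functions $P(X)e^{-|X|^2-|X|^{-2}}$, with $P$ a real polynomial. They are flat at $0$, and they stay Schwartz, holomorphically, under our complex dilations. By density of Hermite functions, the closure of $\mathscr F$ in $\mathcal S$ contains $C_c^\infty(\mathbb R^n\setminus0)$.

### 2.3. Stokes operators

Set $\nu=e^{-i\theta}|\xi|$ and $\mu=((i\tau+\alpha_1|\xi|^2)/\alpha_2)^{1/2}$, with $\operatorname{Re}\mu>0$. On $\Pi(\sigma,\eta)$,
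$$|\mu|^2\simeq|\tau|+|\xi|^2,\qquad\operatorname{Re}\mu\ge c\eta|\mu|,\qquad\operatorname{Re}\mu\ge c|\xi|^2/|\mu|.\tag{1}$$
For the last inequality write $\mu=\mu_1+i\mu_2$. Then
$$c|\xi|^2\le\operatorname{Re}(\alpha_2\mu^2)\le-\mu_2^2\operatorname{Re}\alpha_2+2\mu_1|\mu|\le2\mu_1|\mu|.$$

Let $\mathcal G=e^{i\omega}(\partial_t-L)^{-1}$ on $\mathbb R^3\times\mathbb R$. For fixed $(\xi,\tau)$ it is convolution in $y$ with $e^{2i\theta}\Gamma_\mu$, where $\Gamma_\mu=e^{-\mu|y|}/(2\mu)$.

For boundary data on $\mathbb R^2\times\mathbb R$, define multipliers in $(\xi,\tau)$ by
$$\mathcal Hs=e^{-\mu y}\Big(s,\frac{ie^{-i\theta}\xi\cdot s}{\mu}\Big),\qquad
\mathcal Wg=\Big(-\frac{i\xi}{|\xi|}\mu M,\ e^{-\nu y}+\nu M\Big)g,\qquad M=\frac{e^{-\nu y}-e^{-\mu y}}{\mu-\nu}.$$
Both are divergence free. Both solve the homogeneous Stokes system for $y>0$, since their $e^{-\mu y}$ parts are caloric and the $e^{-\nu y}$ part is a gradient. The trace of $\mathcal Wg$ is $(0,g)$. Moreover
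$$|\partial_y^n\mathcal W|\le C_n\big(|\mu|^ne^{-c\,y\operatorname{Re}\mu}+|\xi|^ne^{-c|\xi|y}\big).\tag{2}$$
For $|\mu|\ge2|\xi|$ this follows from the formula. Otherwise use $M=y\int_0^1e^{-(\nu+r(\mu-\nu))y}dr$ and (1). The same two formulas show that a derivative in $\xi$ costs at most $C/(\eta|\xi|)$ in (2), and a derivative in $\tau$ at most $C/(\eta|\mu|^2)$.

On fields in $\Omega\times[0,\infty)$ define $\mathcal T=\mathcal P\mathcal T_0$ as follows, restricting all outputs to $\Omega\times[0,\infty)$.

- If $\Omega=\mathbb R^3$, let $\mathcal T_0F=\mathcal GEF$ and $\mathcal P=\mathbb P$.
- If $\Omega=\mathbb R^3_+$, let $\mathcal T_0F=V-\mathcal H(V'|_{y=0})$ with $V=\mathcal G\mathbb PE^yEF$, and let $\mathcal PU=U-\mathcal WE(U_3|_{y=0})$.

Then $\mathcal TF$ is divergence free and vanishes on $\partial\Omega$, and $(\partial_t-L)\mathcal TF-e^{i\omega}F$ is curl free. We do not prescribe its initial value. These operators depend holomorphically on the scaling parameters, and for real parameters they are conjugates by dilations. Hence they map families to families.

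A *wave* is a family $v=e^{tL}(b\circ D_z)$, where $b$ is real and divergence free and $z\mapsto b\circ D_z\in\mathcal S(\mathbb R^3)$ extends holomorphically to $|\operatorname{Im}z|<\sigma$. If $\Omega=\mathbb R^3$ we require $b$ to be mirror symmetric. If $\Omega=\mathbb R^3_+$ we require $b'$ odd and $b_3$ even in $y$. In both cases $\mathcal Pv$ solves the homogeneous Stokes problem in $\Omega$.

### 2.4. Estimates uniform over all slices

Let $\hat f$ be the Fourier transform in $x'$, and put $[f]_p(\xi)=\|\hat f(\xi)\|_{L^p_yH^1_t}$. Define $[f]_p^*$ likewise, with $H^1_t$ replaced by the norm $\|g\|_*=\|g\|_{L^\infty_t}+\|\partial_tg\|_{L^2_t}$. We use the Banach spaces with norms
$$\|F\|_X=\sup_\xi\langle\xi\rangle^3[F]_1,$$
$$\|u\|_Y=\sup_\xi\langle\xi\rangle^3\Big([\nabla u]_\infty+|\xi|^{3/2}[u]_2+|\xi|^{5/4}[u]_2^*+|\xi|^{7/4}[u_3]_1^*\Big).$$

**Lemma 1.** *Uniformly on $\Pi(\sigma,0)$, for all $\rho\ge1$ and all waves $v$,*
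$$\sup(|u|+|\nabla u|)+\|\chi_\rho u\|_Y\le C\|u\|_Y,\qquad\|u\cdot\nabla w\|_X\le C\|u\|_Y\|w\|_Y,$$
$$\|\mathcal TF\|_Y\le C\|F\|_X,\qquad\|\mathcal Pv\|_Y\le C\|v(0)\|_{W^{7,1}}.$$

*Proof.* The supremum bound follows by integrating in $\xi$, since $[u]_\infty\le C|\xi|^{-1}[\nabla u]_\infty$.

Multiplication by $g$ has norm at most $C\|g\|_*$ on both time spaces. The time factor of $\chi_\rho$ has bounded $*$-norm. The transform of its space factor is $O(\rho^2\langle\rho\xi\rangle^{-10})$, and convolution with this sends $|\xi|^{-s}\langle\xi\rangle^{-3}$ to at most $C(|\xi|+1/\rho)^{-s}\langle\xi\rangle^{-3}$ for $0\le s<2$. Since $\nabla\chi_\rho$ has an extra factor $1/\rho$, the cutoff bound follows.

For the product,
$$[u\cdot\nabla w]_1\le C\,[u]_2^**(|\xi|[w]_2)+C\,[u_3]_1^**[\nabla w]_\infty .$$
Each convolution is at most $C\langle\xi\rangle^{-3}\|u\|_Y\|w\|_Y$, because $\frac54+\frac12=\frac74<2$.

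For the linear estimates put $\mathsf e=\exp(-c|\xi|^2|y|/|\mu|)$. For $s>0$,
$$\sup_\tau|\mu|^{-s}\mathsf e\le C|\xi|^{-s}(1+|\xi||y|)^{-s}.$$
Also $\|g\|_*\le C\||\partial_t|^{1/8}g\|_{H^1}$ and $|\tau|^{1/8}\le C|\mu|^{1/4}$. Use Plancherel in $t$, then the Minkowski and Young inequalities in $y$. For kernels acting on $L^1_yH^1_t$, or on boundary data in $H^1_t$, we get two rules.

- **(i)** If $|\mathsf k|\le C|\mu|^{-1}\mathsf e$ and $|\partial_y\mathsf k|\le C\mathsf e$, the first three terms of the $Y$-norm are controlled. (Take $s=1$ and $s=3/4$.)
- **(ii)** If $|\mathsf k|\le C|\xi||\mu|^{-2}\mathsf e$, the fourth term is controlled. (Take $s=7/4$.)

The projector $\mathbb P$ is bounded for each $[\cdot]_p$. Indeed, apart from constants, its entries are convolutions with bounded multiples of $|\xi|^2\Gamma_\nu$ and $|\xi|\Gamma_\nu'$.

So let $G$ be divergence free on $\mathbb R^3\times\mathbb R$, and let $V=\mathcal GG$. Rule (i) applies by (1). Further,
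$$V_3=e^{2i\theta}\mu^{-2}(G_3+\Gamma_\mu'*\partial_yG_3),\qquad\partial_yG_3=-ie^{-i\theta}\xi\cdot G'.\tag{3}$$
The first term contributes at most $C|\xi|^{-7/4}[G]_1$ to $[V_3]_1^*$, and rule (ii) handles the second. This proves the bound for $\mathcal T$ in $\mathbb R^3$.

In the half-space, $\|\mu V'|_{y=0}\|_{H^1}\le C[G]_1$. So both rules apply to the $\mathcal H$ term. We also have $\|G_3|_{y=0}\|_{H^1}\le[\partial_yG_3]_1$. Hence (3) shows that $g=(V-\mathcal H(V'|_{y=0}))_3|_{y=0}$ satisfies
$$\|\mu^2g\|_{H^1}\simeq\|\partial_tg\|_{H^1}+|\xi|^2\|g\|_{H^1}\le C|\xi|[G]_1.\tag{4}$$
This bound survives restriction to $t>0$ followed by $E$. By (2), both rules apply to the kernel $|\xi|\mu^{-2}\mathcal W$.

Finally, extend a wave to $t<0$ by $\varphi(t)(v(0)+tLv(0))$. The extension equals $\mathcal GG$ for a divergence-free $G$ with $\|G\|_X\le C\|v(0)\|_{W^{7,1}}$, so the same argument applies. ∎

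### 2.5. The nonlinear equation

**Lemma 2.** *The field $a$ is a uniform limit of real initial values of families $v^\circ$ on $\Pi(2\sigma_*,0)$ with the following properties. Each solves the homogeneous Stokes problem in $\Omega$ and is mirror symmetric if $\Omega=\mathbb R^3$. Its $Y$-norm is bounded over all slices. On $\Pi(2\sigma_*,\eta)$, each of its space-time Schwartz seminorms grows at most polynomially in $1/\eta$.*

*Proof.* Write $a$ as the curl of a field in $C_c^\infty(\mathbb R^3_+)$. Extend the components of this potential evenly or oddly, so that its curl has the parity required of a wave. Approximate the potential uniformly in $C^1$ by real finite sums of products $f_1(x')f_2(y)$ of the same parity, with $\hat f_1\in\mathscr F(\mathbb R^2)+i\mathscr F(\mathbb R^2)$ and $f_2\in\mathscr F(\mathbb R)$.

Let $v$ be the wave generated by the curl of such an approximation. Its transform is flat at $\xi=0$, so $v$ is Schwartz in $(x,t)$, uniformly over slices. In $\mathbb R^3$ take $v^\circ=v$.

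In $\mathbb R^3_+$, the function $g=\mathbf 1_{t>0}v_3|_{y=0}$ is Schwartz on $\mathbb R^2\times\mathbb R$, because $v(0)$ is flat at $y=0$. Take $v^\circ=v-\mathcal Wg$. The $Y$-bound follows from (4). The Schwartz bounds follow from (2) and flatness at $\xi=0$. On the real slice, $\mathcal W$ is bounded and holomorphic in $\operatorname{Im}\tau<0$. It is therefore causal, so $\mathcal Wg=0$ at $t=0$. ∎

Fix one such $v^\circ$. For a wave $v$ we solve
$$u=u^{\rm lin}-\mathcal T(u\cdot\nabla u),\qquad u^{\rm lin}=\varepsilon v^\circ+\mathcal Pv.\tag{5}$$
By Lemma 1 there is a small $\varepsilon_*>0$ such that Picard iteration converges whenever $\|u^{\rm lin}\|_Y\le\varepsilon_*$ on $\Pi(\sigma,0)$. The solution is a family. It is Lipschitz in $u^{\rm lin}$ for the $Y$-norm, and mirror symmetric if $\Omega=\mathbb R^3$. Its real slice solves (NS). Our task is to choose $v$.

**Lemma 3.** *Suppose a family has $\|f\|_Y\le1$ on $\Pi(\sigma,0)$ and $\|f\|_Y\le A\le1$ on $\Pi(\sigma,\eta)$. Then $\|f\|_Y\le CA^{\eta'/\eta}$ on $\Pi(\sigma,\eta')$ for $0<\eta'<\eta$.*

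*Proof.* Fix $\theta$ and apply the three-lines theorem to the $Y$-valued function $e^{z'^2}f_{i\theta,z'}$. A real shift $s$ of $z'$ is a time dilation, which changes the norm by at most $e^{|s|/2}$. ∎

**Lemma 4.** *For a wave,*
$$\|\partial^\gamma\mathcal Pv\|_Y\le C_\gamma\max_{|\gamma'|\le|\gamma|}\|\partial^{\gamma'}v(0)\|_{W^{7,1}}.$$
*Suppose that on a slice in $\Pi(\sigma,\eta)$, $\eta>0$, we have $\|\partial^\gamma u^{\rm lin}\|_Y\le BT^{|\gamma|}$ for $|\gamma|\le n$, where $B,T\ge1$. Then the solution of (5) satisfies*
$$|\partial^\gamma u|\le C_n(B/\eta)^{C_n}T^{|\gamma|}\qquad(|\gamma|\le n).$$

*Proof.* Call derivatives in $(x',t)$ tangential. They commute with our operators, except that $E$ becomes $E_j$. By (2), $n$ normal derivatives of an $\mathcal H$ or $\mathcal W$ term cost $|\mu|^n\le C_n(1+|\xi|+|\tau|)^n$. They are therefore controlled in $Y$ by tangential derivatives of the input. This proves the first claim.

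For the second, we prove uniform bounds for the Picard iterates by induction on $|\gamma|$. Write $F=u\cdot\nabla u$.

First let $\gamma$ be tangential. We bound $\|\partial^\gamma F\|_X$, and hence $\|\partial^\gamma u\|_Y$. By the Leibniz rule and induction, only $\partial^\gamma u\cdot\nabla u+u\cdot\nabla\partial^\gamma u$ needs attention. If there is no time derivative, these terms are absorbed by smallness.

Otherwise write $\partial^\gamma=\partial_t\partial^{\gamma'}$. Before restricting to $t\ge0$, split $\partial^\gamma\mathcal TF=f_{\rm lo}+f_{\rm hi}$ at $|\tau|=\Lambda\ge1$. The kernels in Lemma 1, with (2) and $\operatorname{Re}\mu\ge c\eta|\mu|$, give
$$\|f_{\rm lo}\|_Y\le C_\gamma\Lambda\|\partial^{\gamma'}F\|_X,\qquad[f_{\rm hi}]_1+[\nabla f_{\rm hi}]_1\le C_\gamma\eta^{-1}\Lambda^{-1/2}[\partial^\gamma F]_1.$$
Pair the second bound with those for $[u]_\infty$ and $[\nabla u]_\infty$, and take $\Lambda=C'_\gamma\eta^{-2}$. Then $\|\partial^\gamma F\|_X$ for one iterate is at most half its value for the preceding iterate, plus a term of the required size.

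For normal derivatives use the algebra norm $\int[f]_\infty d\xi$. It dominates $\sup|f|$, and $\mathbb P$ and the extensions are bounded for it. Derivatives with at most one $\partial_y$ are already controlled, as are all boundary terms. For the remaining term $V=\mathcal GG$, with $G=\mathbb PEF$ or $\mathbb PE^yEF$, use
$$\alpha_2\partial_y^2V=(\partial_t-\alpha_1\Delta_{x'})V-e^{i\omega}G$$
and induct on the number of normal derivatives. ∎

## 3. Localization and the inductive step

Let $R$ be large and $m\ge m_0:=10\beta^{-3}$. Put
$$\kappa=\frac1{100m},\quad\ell=\lceil200m^2\rceil,\quad\delta=R^{-m},\quad\eta=\frac1{\log R},\quad K=R^\beta,\quad\rho=R^{1-\kappa},\quad\tilde\rho=R^{1+\kappa}.$$

We write $A\lessapprox B$ if $A\le C_sR^sB$ for every $s>0$. A quantity is *negligible* if it is $O(R^{-n})$ for every $n$. Implicit constants may depend on $m$, $v^\circ$, the indices in the estimate, and the constants in the hypotheses. They do not depend on $R$ or on the slice in $\Pi(\sigma,\eta)$. In particular $\eta^{-n}\lessapprox1$.

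**An unsubscripted exponent $C$, as in $R^C$ or $K^C$, is absolute.** It is independent of $m$, $\beta$ and all indices. Finitely many such exponents occur. We fix $\beta<1/100$ so that $C\beta\le1/10$ for all of them.

For $1\le T\le r\le R^2$, write $f=O_{r,T}(A)$ if
$$|\partial^\gamma f|\lessapprox AT^{|\gamma|}(1+|x|/r+|t|/T)^{-N}\quad\text{for all }\gamma,N.$$
Abbreviate $O_r=O_{r,r^\beta}$. We use the same notation for functions of fewer variables.

**Lemma 5.** *Let $n$ and $s>0$ be fixed.*

- *(a) If $f=O_{r,T}(R^n)$ and $|f|\lessapprox A$ with $A\ge R^{-n}$, then $f=O_{r,T}(A)$.*
- *(b) If $f=O_{r,T}(A)$, then $\|f\|_X+\|f\|_Y\lessapprox Ar^C$.*
- *(c) If $f=O_r(R^n)$ and $r'\ge rR^s$, then $(1-\chi_{r'})f=O_r(R^{-N})$ for every $N$.*
- *(d) If $f=O_{r,T}(A)$, then $\mathcal T_0f=O_{r,T}(Ar^C)$.*

*Proof.* For (a), apply the Landau–Kolmogorov interpolation inequality on cubes of side $1/T$, using arbitrarily high derivatives and weights. Part (b) involves only a fixed number of derivatives. Part (c) follows from flatness of $1-\chi$.

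For (d), note that on $\mathbb R^3\times\mathbb R$ the bound $O_{r,T}(A)$ is equivalent, up to a factor $r^C$, to the Fourier bounds
$$|\partial_\zeta^\gamma\partial_\tau^j\tilde f|\lessapprox Ar^{|\gamma|}T^j\big(1+(|\zeta|+|\tau|)/T\big)^{-N}.$$
The extensions $E$ and $E^y$ preserve the class. Their vanishing moments let us insert the factors $\min(1,T|\tau|)^N$ and $\min(1,r|k|)^N$, respectively.

These factors absorb the singularities of the multipliers. A derivative of the symbol of $\mathbb P$ costs at most $C/|k|$. The symbol of $\mathcal G$ is at most $C/(\eta(|\tau|+|\zeta|^2))$. For $\mathcal G$ and $\mathcal H$, a $\tau$-derivative costs $C/(\eta|\tau|)$ and a $\zeta$-derivative costs $C/(\eta|\tau|^{1/2})$. For $\mathcal H$, a factor $y$ also costs $C/(\eta|\tau|^{1/2})$, and $\partial_y$ costs $|\mu|$. ∎

Thus only $\mathcal P$ creates tails. We measure them using *test polynomials* $h$.

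- In $\mathbb R^3$, let $h$ run over a fixed real homogeneous basis of the harmonic polynomials that are even in $y$, omitting degrees $0$ and $1$. Put $d(h)=\deg h-2$ and $Q_h[U]=\int U\cdot\nabla h\,dx$.
- In $\mathbb R^3_+$, let $h$ run over the nonconstant monomials in $x'$. Put $d(h)=\deg h-1$ and $Q_h[U]=\int U_3(x',0,t)\,h\,dx'$.

By Lemma 5(d),
$$f=O_{r,T}(A)\quad\Longrightarrow\quad|Q_h[\mathcal T_0\operatorname{div}f]|\lessapprox Ar^{d(h)+C}.\tag{6}$$

For a solution of (5), put $\Theta_\rho=1-(1-\chi_\rho)^2$ and
$$u^\sharp=(1-\chi_\rho)u,\qquad U=v-\mathcal T_0\operatorname{div}(\Theta_\rho\,u\otimes u).$$
Then
$$u=\varepsilon v^\circ+\mathcal PU-\mathcal T\operatorname{div}(u^\sharp\otimes u^\sharp).\tag{7}$$

By Lemmas 4 and 5, $U$ is a family of Schwartz functions, locally uniformly in the parameters. So $Q_h[U]$ is holomorphic in $(z,z')$. For real parameters it depends only on $e^{z'}t$, by a change of variables. The identity theorem gives the key fact:

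> $Q_h[U]$ does not depend on $\theta$. It is a single holomorphic function of the complex time $e^{i\omega}t$ in the sector $|\omega|<\frac\pi2+2\sigma$.

**Proposition 6.** *Let $\sigma-2\eta\ge\sigma_*$ and $\varepsilon\le1$. Assume $\|u^{\rm lin}\|_Y\le\varepsilon_*/2$ on $\Pi(\sigma,0)$. Assume that on $\Pi(\sigma,\eta)$:*

- **(H0)** *$v=O_\rho(1)$ and $\|\partial^\gamma v(0)\|_{W^{7,1}}\lessapprox\rho^{\beta|\gamma|}$ for all $\gamma$;*
- **(H1)** *$\|u^\sharp\|_Y\le\delta^{3/4}$;*
- **(H2)** *$|u|+|\nabla u|\le R^{-1/\beta}$ for $|x|\ge K$;*
- **(H3)** *$|Q_h[U]|\le\delta R^{d(h)}$ for $d(h)\le\ell$.*

*Let $R$ be large in terms of $m$, $v^\circ$ and the constants in (H0). Then there is a wave $w$ such that on $\Pi(\sigma-2\eta,\eta')$, for all $0<\eta'\le\eta$ and $|\gamma|\le N$,*
$$|\partial^\gamma w|\le C_{m,N}\,\eta'^{-C_{m,N}}\,\delta^{1/2}K^{|\gamma|}(1+|x|/R+t/K)^{-N}.\tag{C0}$$
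*Here $C_{m,N}$ is independent of the constants in (H0).*

*Let $\tilde u,\tilde U$ correspond to the wave $v+w$ and the radius $\tilde\rho$. On $\Pi(\sigma-2\eta,\eta)$:*

- **(C1)** *$\|(1-\chi_{\tilde\rho})\tilde u\|_Y\le\delta^{9/10}$;*
- **(C2)** *$|\tilde u-u|\le\delta^{1/2}R^{-1/2}$;*
- **(C3)** *$|Q_h[\tilde U]|\le\delta R^{-1/4}\tilde\rho^{\,d(h)}$ for $d(h)\le2\ell$.*

Since $w(0)$ does not depend on $\omega$, (C0) and Lemma 1 show that $\tilde u$ exists and that
$$\|\mathcal Pw\|_Y+\|\tilde u-u\|_Y\le\delta^{1/3}\quad\text{on all of }\Pi(\sigma-2\eta,0).\tag{8}$$

## 4. Proof of Proposition 6

Write $Q_h=Q_h[U]$ and $\bar\delta=\delta R^{-1/2}$.

### 4.1. Small moments give a small tail

Lemma 4 gives $|\partial^\gamma u|\lessapprox\rho^{\beta|\gamma|}$, so $U=O_\rho(R^C)$. Hence $|Q_h|\lessapprox R^C\rho^{d(h)}$. Since $(\rho/R)^\ell\le\delta^2$, this covers the degrees omitted from (H3). By Lemma 5(a),
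$$Q_h=O_\rho(\delta R^{d(h)})\quad\text{for every }h.\tag{9}$$
We claim that
$$u=O_R(R^C)+u^{\rm rem},\qquad\|u^{\rm rem}\|_Y\lessapprox\delta R^C.\tag{10}$$

First,
$$\operatorname{div}(u^\sharp\otimes u^\sharp)=u^\sharp\cdot\nabla u^\sharp+(\operatorname{div}u^\sharp)u^\sharp.$$
The first term has $X$-norm at most $C\delta^{3/2}$. The second is pointwise at most $C\delta^{3/2}$, and it is $O_\rho(1)$ because $\operatorname{div}u^\sharp=-u\cdot\nabla\chi_\rho$. By Lemma 5(a,b), the last term of (7) may be put into $u^{\rm rem}$. It remains to treat $\mathcal PU$.

*Half-space.* Let $g=U_3|_{y=0}$. As $U$ is Schwartz and divergence free, $\hat g(0,t)=0$; this is the flux identity also used in [12]. By (9), $|\partial_\xi^\gamma\hat g(0,t)|\lessapprox\delta R^{|\gamma|}$. For $|\gamma|=\ell$ this bound holds at every $\xi$, since $g=O_\rho(R^C)$. Taylor's formula gives $|\hat g|\lessapprox\delta$ for $|\xi|\le2/R$.

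Define $g_1$ by $\hat g_1=\varphi(R\xi)\hat g$. Then $g_1=O_R(\delta)$ by Lemma 5(a), and $\hat g_1(0,t)=0$. The argument following (4) gives $\|\mathcal WEg_1\|_Y\lessapprox\delta R^C$. The transform of $E(g-g_1)$ vanishes for $|\xi|\le1/R$ and is flat at $\tau=0$. So (2) gives $\mathcal WE(g-g_1)=O_R(R^C)$, as in Lemma 5(d).

*Whole space.* Let $f=\operatorname{div}U$, and let $\mathcal Ff$ be its Fourier transform in $x$. Put $\zeta_\theta=D_{-i\theta}\zeta$. Write the Taylor polynomial of $\mathcal Ff$ at $0$, of degree $\ell-1$, as $P_0+(\zeta_\theta\cdot\zeta_\theta)P_1$ with $P_0$ harmonic in $\zeta_\theta$.

The harmonic projection of $(x\cdot\zeta)^n$ in $\zeta$ is a zonal harmonic, so it is also harmonic in $x$. The coefficients of degree $n$ in $P_0$ are therefore combinations of the integrals $\int fh$, with $h$ harmonic and homogeneous of degree $n$. These vanish for $n\le1$, because $\int U=0$. They vanish for $h$ odd in $y$, by symmetry. The others are combinations of the $Q_h$.

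Define $f_1$ by $\mathcal Ff_1=\varphi(R\zeta)(\mathcal Ff-(\zeta_\theta\cdot\zeta_\theta)P_1)$. As above, $f_1=O_R(\delta)$. The $y$-kernel of $\nabla\Delta^{-1}$ is $O(e^{-c|\xi||y|})$, and its $y$-derivative is a point mass plus $O(|\xi|e^{-c|\xi||y|})$. Thus $\|\nabla\Delta^{-1}f_1\|_Y\lessapprox\delta R^C$. Finally, the transform of $-\Delta^{-1}(f-f_1)$ is
$$\frac{(1-\varphi(R\zeta))\mathcal Ff}{\zeta_\theta\cdot\zeta_\theta}+\varphi(R\zeta)P_1,$$
so $\nabla\Delta^{-1}(f-f_1)=O_R(R^C)$. This proves (10).

### 4.2. Laplace inversion

Let $\mathcal C$ consist of the rays $\arg s=\pm(\frac\pi2+2\sigma-2\eta)$, oriented upward. Define
$$q_h(\lambda)=\frac1{2\pi i}\int_{\mathcal C}e^{\lambda s}Q_h(s)\,ds,\qquad|\arg\lambda|<2\sigma-2\eta.$$
Here $|e^{\lambda s}|\le1$. The function $q_h$ is holomorphic, and real for $\lambda>0$. With $T=\rho^\beta=K^{1-\kappa}$, estimate (9) gives
$$|q_h(\lambda)|\lessapprox\delta R^{d(h)}T\min(1,T|\lambda|,T/|\lambda|)^N.\tag{11}$$
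For large $\lambda$, integrate by parts; the terms at the vertex cancel. For small $\lambda$, subtract the Taylor polynomial of $e^{\lambda s}$ and use $\int_{\mathcal C}s^jQ_h\,ds=0$. In particular, for large $R$ we have $|q_h|\le\delta R^{d(h)}K$ whenever $d(h)\le2\ell$. Only this last bound will be used for (C0).

From now on $|\theta|<\sigma-2\eta$, and $\lambda$-integrals run along $\arg\lambda=-2\theta$. For the complex times $t$ of the slice, Fubini's theorem and Cauchy's formula give $Q_h(t)=\int e^{-\lambda t}q_h\,d\lambda$. Put
$$S(\lambda)=\chi(\lambda/K)-\chi(K\lambda),\qquad Q_h^*(t)=\int e^{-\lambda t}S(\lambda)^2q_h(\lambda)\,d\lambda.$$
We have $|1-S^2|\le C_n((|\lambda|/K)^n+(K|\lambda|)^{-n})$ and $T/K=R^{-\beta\kappa}$. So (11) shows that **$Q_h-Q_h^*$ is negligible.**

We use two kinds of heat flows as building blocks.

*One-dimensional flows.* Suppose $f(t,y)$ has initial transform $|k|^j(Sq)(c_0k^2)$. Here $0\le j\le3$, $c_0\in\{1,2\}$, and $q$ is holomorphic with $|q|\le1$ in the sector above. On a slice, $k$ is replaced by $e^{-i\theta}k$ and $|k|$ by $e^{-i\theta}|k|$, with a Jacobian factor $e^{-i\theta}$. On $\Pi(\sigma-2\eta,\eta')$,
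$$|\partial^\gamma f|\le C_N\eta'^{-C_N}K^{2+|\gamma|}\big(1+(|y|+t)/K\big)^{-N}\qquad(|\gamma|\le N).\tag{12}$$
Indeed, by Cauchy's estimates each $k$-derivative costs $C/(\eta'|k|)$. By the heat factor, each power of $t$ costs $C/(\eta'k^2)$. Both are absorbed by $|S(\lambda)|\le C_n\min(1,K|\lambda|,K/|\lambda|)^n$. If $q=1$, (12) also holds with a horizontal coordinate in place of $y$.

*Planar flows.* Let $\Phi$ be in $\mathscr F(\mathbb R^2)$, or be a derivative of such a function. Write $\Phi(s,X)$ for its heat flow. Uniformly over slices,
$$|\partial^\gamma\Phi(s,X)|\le C_{\gamma,N}(1+s)^N(1+|X|)^{-N},\qquad\Phi\text{ is flat at }(s,X)=(0,0).\tag{13}$$
The bound follows by Fourier transformation. Flatness follows from the heat equation.

### 4.3. What the correction must satisfy

We construct $w$ satisfying (C0) such that $W=\mathcal Pw$ has the following properties on $\Pi(\sigma-2\eta,\eta)$.

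- **(W1)** $|\partial^\gamma W|\lessapprox\delta^{1/2}R^{-3/4}K^{C+|\gamma|}$, $\ \|W\|_Y\lessapprox\delta^{1/2}R^C$, and $\|W-w\|_Y\lessapprox\delta R^C$.
- **(W2)** $|W|+|\nabla W|\lessapprox\bar\delta K^C$ for $|x|\le R^{1-\kappa/2}$.
- **(W3)** $\|W\cdot\nabla W\|_X\lessapprox\bar\delta K^C$.
- **(W4)** $\big|Q_h[w-\mathcal T_0\operatorname{div}(\Theta_{\tilde\rho}W\otimes W)]+Q_h^*\big|\lessapprox\bar\delta K^C\tilde\rho^{\,d(h)}$ for $d(h)\le2\ell$.

The formulas for $w$ are written on the real slice and continued analytically. Sums over $h$ run over $d(h)\le2\ell$.

### 4.4. The correction in the half-space

Choose $\Phi_h\in\mathscr F(\mathbb R^2)^2$ with $\int h'\operatorname{div}\Phi_h=-\mathbf 1_{h=h'}$. This is possible because the gradients $\nabla h'$ are linearly independent. Let $f_h$ be the one-dimensional heat flow with initial transform $2\pi|k|S(k^2)^2q_h(k^2)$. It is even in $y$, and $f_h(t,0)=Q_h^*(t)$. Put
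$$Z=\sum_hR^{-2-d(h)}f_h(t,y)\,\Phi_h(t/R^2,x'/R),\qquad w=(-\partial_yZ,\ \operatorname{div}_{x'}Z).$$

This is a wave. By (12) and (13), it satisfies (C0) even with $\delta R^{-2}K^C$ in place of $\delta^{1/2}$. The transform of $E(w_3|_{y=0})$ is
$$\lessapprox\delta K^C|\xi|(1+R|\xi|+|\tau|/K)^{-N}.$$
So (2) gives $|\partial^\gamma W|\lessapprox\delta R^{-2}K^{C+|\gamma|}$. Lemmas 1 and 5 give $\|W\|_Y+\|w\|_Y\lessapprox\delta R^C$. This proves (W1)–(W3).

By (6), the quadratic term in (W4) is $\lessapprox\delta^2\tilde\rho^{\,d(h)+C}$. For the linear term,
$$Q_{h'}[w]=\sum_hR^{d(h')-d(h)}Q_h^*(t)\int h'\operatorname{div}\Phi_h(t/R^2,X)\,dX.$$
The integral is a polynomial in $t/R^2$ with constant term $-\mathbf 1_{h=h'}$. By (12), $|Q_{h'}[w]+Q_{h'}^*|\lessapprox\delta K^CR^{d(h')-2}$. This proves (W4).

### 4.5. The correction in the whole space

Now $W=w$ and $Q_h[w]=0$, so the cancellation must come from $w\otimes w$.

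Let $\mathscr H$ be the span of the test polynomials with $d(h)\le2\ell$. For a unit vector $n$, a *profile* on the plane $n^\perp$ is a field $\Phi=n\times\nabla\phi$ with $\phi\in\mathscr F(n^\perp)$. We allow either $n=e_3$, or horizontal $n$ with $\phi$ odd in $y$. For two profiles on one plane, define $B(\Phi,\Psi)\in\mathscr H^*$ by
$$B(\Phi,\Psi)(h)=\int_{n^\perp}\nabla^2h:\Phi\otimes\Psi .$$

**Lemma 7.** *There are pairwise nonparallel normals $n_0=e_3,n_1,\dots,n_I$, profiles $\Phi_i$ on $n_i^\perp$, and profiles $\Psi_h$ on $e_3^\perp$, such that*
$$\sum_{i=0}^IB(\Phi_i,\Phi_i)=0,\qquad2B(\Phi_0,\Psi_h)(h')=\mathbf 1_{h=h'}.$$

*Proof.* At first allow stream functions in $C_c^\infty(n^\perp\setminus0)$.

On $e_3^\perp$, choose $\phi_0$ equal to $X_1^2$, $X_2^2$ and $X_1X_2$ on three disjoint discs. Suppose $h\in\mathscr H$ satisfies $B(\Phi_0,\Psi)(h)=0$ for all $\Psi$. Integration by parts gives
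$$h_{11}\phi_{0,22}+h_{22}\phi_{0,11}-2h_{12}\phi_{0,12}=0\quad\text{on }y=0.$$
So the polynomial $h(\cdot,0)$ has zero Hessian. It has no affine part, hence vanishes. Since $h$ is harmonic and even in $y$, $h=0$. Thus $\Psi\mapsto B(\Phi_0,\Psi)$ is onto $\mathscr H^*$.

Next we show that the vectors $B(\Phi,\Phi)$ with horizontal $n$ generate $\mathscr H^*$ as a convex cone. Otherwise some nonzero $h\in\mathscr H$ has $B(\Phi,\Phi)(h)\ge0$ for all of them. Given $x_0\in\mathbb R^3_+$, choose a horizontal $n\perp x_0$. Test with the odd extension of $s^{-1}b(x)\sin(s(n\times x_0)\cdot x)$, where $b$ is a bump near $x_0$. Let $s\to\infty$ and then shrink the bump. We obtain $x_0\cdot\nabla^2h(x_0)x_0\ge0$.

By symmetry and continuity this holds on all of $\mathbb R^3$. But if $h_j$ are the homogeneous parts of $h$, then $x\cdot\nabla^2h(x)x=\sum_jj(j-1)h_j$. This function is harmonic and vanishes at $0$. By the minimum principle it is zero, so $h=0$, a contradiction.

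We can therefore choose finitely many $B(\Phi_i,\Phi_i)$, $i\ge1$, whose convex hull has $0$ in its interior. This property and the surjectivity above persist under small perturbations. Make the normals nonparallel by small rotations about the vertical axis, and approximate all stream functions in $\mathscr F$, keeping parity. Rescaling $\Phi_1,\dots,\Phi_I$ gives the first identity. Surjectivity gives the second. ∎

Let $f_0$ and $f_h$ be the one-dimensional heat flows with initial transforms $S(2k^2)$ and $8\pi|k|^3S(2k^2)q_h(2k^2)$. Parseval's formula and the substitution $\lambda=2k^2$ give
$$\int f_0f_h\,dy=\int\lambda e^{-\lambda t}S^2q_h\,d\lambda=-\frac{d}{dt}Q_h^*.\tag{14}$$
Let $A=\delta^{1/2}R^{1/4}$, and let $\pi_i$ be the orthogonal projection onto $n_i^\perp$. Put
$$w=\frac AR\sum_{i=0}^If_0(t,n_i\cdot x)\,\Phi_i\Big(\frac t{R^2},\frac{\pi_ix}R\Big)+\frac1{AR}\sum_hR^{-d(h)}f_h(t,y)\,\Psi_h\Big(\frac t{R^2},\frac{x'}R\Big).$$
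Each summand is caloric, divergence free and mirror symmetric. The map $D_z$ preserves each line $\mathbb Rn_i$ and each plane $n_i^\perp$. So $w$ is a wave, with the same product structure on every slice.

By (12) and (13), each summand decays rapidly outside a slab of thickness $K$ and width $R$, and for $t\gg K$. The amplitudes in the two sums are $\lessapprox K^CA/R$ and $\lessapprox K^CA/R^{3/2}$, respectively. This gives (C0) and (W1).

For $|x|\le R^{1-\kappa/2}$, both $w$ and $\nabla w$ are negligible. Use flatness in (13) when $t\le R$, and (12) when $t\ge R$. This gives (W2).

For (W3), consider two summands. If their normals agree, the advecting field is tangent to the plane. The derivative then falls on the planar factor and gains $1/R$. If their normals differ, the slabs meet in volume $O(K^2R)$. In either case the product has $X$-norm $\lessapprox K^CA^2/R=K^C\bar\delta$.

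For (W4), Lemma 5(c) lets us replace $\Theta_{\tilde\rho}$ by $1$. Since $h$ is harmonic,
$$\frac d{dt}Q_h[-\mathcal T_0\operatorname{div}(w\otimes w)]=J_h:=\int\nabla^2h:w\otimes w\,dx,$$
where $d/dt$ is the derivative in complex time. We compute $J_h$ up to errors $\lessapprox\bar\delta K^CR^{d(h)}(1+|t|/K)^{-2}$.

Products with different normals are such errors, by the volume count above. So are products of two terms from the second sum, since $\delta^2/A^2=\bar\delta$. In the remaining products write $x=RX+sn_i$, so that $\nabla^2h(x)=R^{d(h)}\nabla^2h(X+sn_i/R)$. Replacing $s/R$ and $t/R^2$ by $0$ makes errors with an extra factor $K^C/R$, which are again of the stated size.

What remains is
$$A^2R^{d(h)}\Big(\int f_0^2\Big)\sum_iB(\Phi_i,\Phi_i)(h)+2\sum_{h'}R^{d(h)-d(h')}\Big(\int f_0f_{h'}\Big)B(\Phi_0,\Psi_{h'})(h).$$
By Cauchy's theorem, the planar integrals do not depend on the slice, and $\int f_0^2$ is the same along the horizontal and vertical complex lines. By Lemma 7 the expression equals $\int f_0f_h$. Now use (14) and integrate from $t=\infty$. This proves (W4).

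### 4.6. The nonlinear errors

The rest of the proof is the same in both domains. Call $f$ *admissible* if $f=O_{\tilde\rho}(R^C)$ and
$$|f|\lessapprox\bar\delta K^C\big(\mathbf 1_{|x|\le K}+R^{-1/\beta}\big).$$
Split such an $f$ with $\varphi(x/K)$ and apply Lemma 5(a):
$$f=O_{K^2,K^2}(\bar\delta K^C)+O_{\tilde\rho}(\bar\delta K^CR^{-1/\beta}).$$
By Lemma 5(b) and (6),
$$\|f\|_X\lessapprox\bar\delta K^C,\qquad|Q_h[\mathcal T_0\operatorname{div}f]|\lessapprox\bar\delta K^C\tilde\rho^{\,d(h)}.\tag{15}$$
The pointwise condition for admissibility holds in particular if $|f|\lessapprox\delta^{5/4}R^C$.

Put $r=\tilde u-u-W$. Subtracting the two equations (5) gives
$$r=-\mathcal T\big(\tilde u\cdot\nabla r+r\cdot\nabla(u+W)+G\big),\qquad G=u\cdot\nabla W+W\cdot\nabla u+W\cdot\nabla W.$$
By smallness, $\|r\|_Y\le C\|G\|_X$.

In $G$ write $u=\chi_\rho u+u^\sharp$. The terms containing $u^\sharp$ have $X$-norm $\lessapprox\delta^{5/4}R^C$, by (H1) and (W1). The terms containing $\chi_\rho u$ are admissible by (H2) and (W2), because $\chi_\rho u$ and its gradient are negligible for $|x|\ge R^{1-\kappa/2}$. Together with (W3), this gives
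$$\|r\|_Y\lessapprox\bar\delta K^C.\tag{16}$$

Now (C2) follows from (W1) and (16). By (10), (C0), (W1) and (16), $\tilde u$ equals $O_R(R^C)$ plus a field of $Y$-norm $\lessapprox\delta R^C$. Lemma 5(b,c) and Lemma 1 then give (C1).

Finally,
$$\tilde U=U+w-\mathcal T_0\operatorname{div}(\Theta_{\tilde\rho}W\otimes W)-\mathcal T_0\operatorname{div}f,$$
where
$$f=\Theta_{\tilde\rho}\,u^\sharp\otimes u^\sharp-(1-\Theta_{\tilde\rho})\Theta_\rho\,u\otimes u+\Theta_{\tilde\rho}\big(\tilde u\otimes\tilde u-u\otimes u-W\otimes W\big).$$
Lemma 4 gives $|\partial^\gamma\tilde u|\lessapprox K^{|\gamma|}$, so $f=O_{\tilde\rho}(R^C)$.

The first term of $f$ is $O(\delta^{3/2})$, and the second is negligible. In the third, the products $u^\sharp\otimes W$, $W\otimes r$ and $r\otimes r$ are $\lessapprox\delta^{5/4}R^C$. The products $\chi_\rho u\otimes W$ and $u\otimes r$ satisfy the admissible bound by (H2), (W2) and (16).

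Thus $f$ is admissible. By (15), (W4) and the negligibility of $Q_h-Q_h^*$,
$$|Q_h[\tilde U]|\lessapprox\delta R^{-1/2}K^C\tilde\rho^{\,d(h)}.$$
Since $K^C\le R^{1/10}$, this proves (C3) and the proposition. ∎

## 5. Proof of the Theorem

**Choice of parameters.** We apply Proposition 6 repeatedly and index its parameters by $j$. Start with the exponent $m_0$ and
$$v_0=0,\qquad\sigma_0=2\sigma_*,\qquad R_0^{-m_0-1/8}=\varepsilon^2.$$
Thus $\delta_0=\varepsilon^2R_0^{1/8}$, and $R_0\to\infty$ as $\varepsilon\to0$.

Fix large increasing thresholds $R_*(m)$ for $m\in m_0+\frac18\mathbb N_0$, and take $\varepsilon$ so small that $R_0\ge R_*(m_0)$. After step $j$, put
$$v_{j+1}=v_j+w_j,\qquad\sigma_{j+1}=\sigma_j-3\eta_j.$$
Set $m_{j+1}=m_j+\frac18$ if $R_j\ge R_*(m_j+\frac18)$, and $m_{j+1}=m_j$ otherwise. Define $R_{j+1}$ by $\rho_{j+1}=\tilde\rho_j$. Then
$$R_j^{1+\kappa_j}\le R_{j+1}\le R_j^{1+3\kappa_j},\qquad\delta_{j+1}\ge\delta_jR_j^{-1/6},\qquad\ell_{j+1}\le2\ell_j.\tag{17}$$

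While $m_j$ stays constant, $\log R_j$ grows geometrically. Hence $m_j\to\infty$, and always $R_j\ge R_*(m_j)$. With large enough thresholds we also have $R_{j+1}\ge4R_j$ and $\sum3\eta_j<\sigma_*$. By (8), the smallness assumption on $u^{\rm lin}$ persists. It remains to check (H0)–(H3) at every step.

**(H0).** For $i<j$ we have $R_i\le\rho_j$. Sum (C0) over $i<j$, with $\eta'=\eta_j$. This gives (H0) with constants depending only on $m_j$ and the indices. So the thresholds can be fixed in advance, depending only on $m$ and $v^\circ$.

**(H1) and (H3) for $j=0$.** We have $\|u_0-\varepsilon v^\circ\|_Y\le C\varepsilon^2$ and $v^\circ=O_{1,1}(1)$. Lemma 5(c) gives (H1). By Lemmas 4 and 5,
$$\Theta_{\rho_0}u_0\otimes u_0=\varepsilon^2v^\circ\otimes v^\circ+O_{\rho_0}(\varepsilon^3).$$
So (6) gives $|Q_h[U_0]|\lessapprox\varepsilon^2+\varepsilon^3R_0^{d(h)+C}\lessapprox\delta_0R_0^{d(h)-1/8}$, which implies (H3).

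**(H1) and (H3) at step $j+1$.** By (C1), Lemma 3 and (17),
$$\|(1-\chi_{\rho_{j+1}})u_{j+1}\|_Y\le C\delta_j^{0.9/(1+3\kappa_j)}\le\delta_{j+1}^{3/4}\quad\text{on }\Pi(\sigma_{j+1},\eta_{j+1}).$$
Every time angle $\omega$ occurring in $\Pi(\sigma_{j+1},\eta_{j+1})$ also occurs in $\Pi(\sigma_j-2\eta_j,\eta_j)$. The moments do not depend on $\theta$. So (C3) and (17) give (H3).

**(H2).** If $K_j<R_0$, then (8) gives $\|u_j\|_Y\le C\delta_0^{1/3}\le CR_j^{-\beta m_0/3}$, which suffices.

Otherwise let $i<j$ be the last index with $R_i\le K_j$. Then $R_i\ge K_j^{1/2}$, so $\eta_j/\eta_i\ge\beta/2$. Apply Lemma 3 to (H1) at step $i$, and use (8) to compare $u_j$ with $u_i$. On $\Pi(\sigma_j,\eta_j)$ we get
$$\|(1-\chi_{\rho_i})u_j\|_Y\le C\delta_i^{3\beta/8}+C\delta_i^{1/3}\le CR_j^{-3\beta^2m_0/16}=CR_j^{-15/(8\beta)}.$$
For $|x|\ge K_j\ge R_i$ we have $|\chi_{\rho_i}|+|\nabla\chi_{\rho_i}|\le\frac12$. This gives (H2) and completes the induction.

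**The limit.** We now work on the real slice. For large thresholds, (C0) gives $\|w_j(0)\|_{W^{n,1}}\le\delta_j^{1/3}$ whenever $n\le m_j$. Since $m_j\to\infty$, the series $\sum w_j(0)$ converges in every $W^{n,1}$. Hence $u_j$ converges in $Y$ to a real solution $u$ of (5). Lemma 4 uses only these Sobolev norms of the data, so every derivative of $u$ is bounded.

Where $|x|+t\ge2R_j$ we have $|\chi_{\rho_j}|\le\frac12$. So (H1) and (8) give
$$|u(x,t)|\le C\delta_j^{1/3}=CR_j^{-m_j/3}\qquad\text{for }|x|+t\ge2R_j.$$
Since $R_{j+1}\le R_j^2$ and $m_j\to\infty$, $u$ decays faster than every power of $|x|+t$. By interpolation with the bounded higher derivatives, so do all its derivatives.

The field $\Delta u-\partial_tu-u\cdot\nabla u$ is Schwartz and curl free. Define $p$ by integrating its third component from $y=+\infty$. Then $(u,p)$ solves (NS), and $p$ is Schwartz on $y\ge0$. If $\Omega=\mathbb R^3$, then $p$ is even in $y$ by mirror symmetry, so it is Schwartz everywhere.

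Finally, by (C2),
$$\|u-\varepsilon v^\circ\|_{L^\infty}\le C\varepsilon^2+\sum_j\delta_j^{1/2}R_j^{-1/2}\le C\varepsilon^2+C\varepsilon R_0^{-7/16}=o(\varepsilon).$$
This holds for each $v^\circ$ given by Lemma 2. Letting $v^\circ(0)\to a$ sufficiently slowly as $\varepsilon\to0$ proves the Theorem. ∎
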